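\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{atheo}{Theorem}
\renewcommand{\theatheo}{\Alph{atheo}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\mm}{\mathsf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\SLE}{\mathrm{SLE}}

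\title[The self-avoiding polymer at the theta point]{Limit theorems for the self-avoiding polymer at the theta point of Duplantier and Saleur}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{82B41 (primary), 60K35, 60J67, 60F17 (secondary)}

\begin{document}

\begin{abstract}
We study the interacting self-avoiding walk on the honeycomb lattice that Duplantier and Saleur proposed in 1987 to describe a polymer at its collapse point. We prove their predictions $\nu=4/7$ and $\gamma=8/7$, in sharp form, for a chain of fixed length $n$ with a free end. The partition function is asymptotic to $A\,2^n n^{1/7}$. The walk rescaled by $n^{4/7}$ converges, with its time parametrization, to a whole-plane $\SLE_6$ normalized by its Minkowski content. We also obtain a local limit theorem for the endpoint. The main step is a local limit theorem for the length of the path that joins two defects in critical percolation.
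\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\HH$ be the honeycomb lattice, drawn in $\C$ with edges of length one and a vertex at the origin. Its faces are called hexagons. For $n\ge1$, let $\Omega_n$ be the set of self-avoiding walks $w=(w_0,\dots,w_n)$ on $\HH$ with $w_0=0$. We write $|w|=n$ and interpolate $w$ linearly between integer times. A vertex has the parity of $n$ if its graph distance to $0$ does.

Let $H(w)$ be the number of hexagons that border $w$, meaning that they have an edge on $w$. The first step borders two hexagons. Each later step borders exactly one hexagon that the previous step does not, and it is a \emph{self-touching} if this hexagon already borders an earlier step. The number of self-touchings of $w\in\Omega_n$ is therefore
\[
I(w):=n+1-H(w).
\]
The weight $e^{\beta I(w)}$ defines a polymer in a poor solvent, which is expected to be swollen for small $\beta$ and collapsed for large $\beta$. Duplantier and Saleur \cite{DS} argued that the two regimes meet at $\beta=\log2$, the \emph{theta point} of the model. We work at this value and set
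\begin{equation}\label{model}
Z_n:=\sum_{w\in\Omega_n}2^{I(w)},\qquad \bP_n(w):=\frac{2^{I(w)}}{Z_n}.
\end{equation}
The prediction of \cite{DS}, obtained by Coulomb gas methods, is that $2^{-n}Z_n$ grows like $n^{\gamma-1}$ and the size of the walk like $n^\nu$, with
\begin{equation}\label{exps}
\gamma=\tfrac87,\qquad \nu=\tfrac47 .
\end{equation}
These have become the accepted exponents of a non-crossing planar polymer at its collapse transition. See \cite{Na} for their universality, and \cite{Gh} for simulations that relate theta polymers to $\SLE_6$.

A rigorous description of a self-avoiding polymer of fixed length at its collapse point is available when the walk is partially directed. Carmona and P\'etr\'elis found the scaling limit of that model in \cite{CPshape}. Their key tool, developed in \cite{CP}, is a limit theorem for a random walk excursion conditioned on the exact value of its area, which plays the role of the polymer length. For the prudent walk, P\'etr\'elis and Torri \cite{PT} proved that there is a collapse transition and left the scaling limits open. For the honeycomb walk without attraction, the size exponent $3/4$ is the subject of the recent preprint \cite{OAI}, which we do not use.

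The model \eqref{model} has no directional constraint. Its weights have long been known to be those of critical percolation interfaces \cite{WT,CJMS,DS}. These interfaces converge to $\SLE_6$ \cite{Sm,CN7}, a curve of dimension $7/4$ \cite{Be}, and their number of steps converges, after rescaling, to its Minkowski content \cite{GPS,HLS,DGLZ}. Jiang \cite{Ji} proved convergence, modulo parametrization, for radial and whole-plane walks with the same weights. In these theorems the endpoints are prescribed and the length is free. Under $\bP_n$ the length is prescribed, which amounts to conditioning on an event of probability of order $1/n$, and convergence in law says nothing about such an event. Moreover both ends lie in the bulk, so that the walk is not an interface of a percolation configuration. We know of no earlier proof of \eqref{exps} at fixed length, even with an error $o(1)$ in the exponents.

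In this paper we prove \eqref{exps} with exact asymptotics and identify the scaling limit. Let $\cC$ be the space of continuous curves $f:[0,\tau]\to\C$ of finite duration $\tau$, extended by $f(\tau)$ after time $\tau$, with the distance $|\tau-\tau'|+\sup_t|f(t)-f'(t)|$. Let $\eta$ be a whole-plane $\SLE_6$ from $0$ to $1$, that is, a M\"obius image of whole-plane $\SLE_6$ from $0$ to $\infty$. We give $\eta$ its \emph{natural parametrization}: near every intermediate time, the duration of an arc equals its $7/4$-dimensional Minkowski content \cite{LR}. Let $\tau$ be the duration of $\eta$. (Section \ref{sec:conv} shows in passing that this parametrization exists and that $\tau<\infty$.) For $z\in\C\setminus\{0\}$ put
\[
(S_zf)(t):=z\,f\big(|z|^{-7/4}t\big),
\]
so that $S_z\eta$ is a naturally parametrized $\SLE_6$ from $0$ to $z$. Let $U$ be uniform on the unit circle and independent of $\eta$. We define a random curve $\cX$ of duration $1$ by
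\begin{equation}\label{defX}
\EE[F(\cX)]:=\frac{\EE\big[\tau^{-8/7}F(S_{U\tau^{-4/7}}\,\eta)\big]}{\EE[\tau^{-8/7}]}.
\end{equation}
This is $\SLE_6$ normalized by its content. It is the counterpart of the Brownian excursion normalized by its area in \cite{CP}. Below, $\mm\in(0,\infty)$ is the lattice constant that converts numbers of steps into Minkowski content; it is defined in (P4) of Section \ref{sec:known}.

\begin{atheo}\label{thm:a}
We have $0<\EE[\tau^{-8/7}]<\infty$ and, as $n\to\infty$,
\begin{itemize}
\item $Z_n=(A+o(1))\,2^n\,n^{1/7}$, where $A:=\frac{32\pi}{21\sqrt3}\,\mm^{8/7}\,\EE[\tau^{-8/7}]$;
\item under $\bP_n$, the process $\big((\mm n)^{-4/7}w_{nt};\,0\le t\le1\big)$ converges in distribution to $\cX$ for the uniform topology.
\end{itemize}
\end{atheo}

The next theorem describes the size of the polymer more precisely. The power $7/3=1/(1-\nu)$ in its first part is the one predicted by scaling theory.

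\begin{atheo}\label{thm:b}
\begin{enumerate}[(1)]
\item There are $c,C>0$ such that $\bP_n(\max_i|w_i|\ge Kn^{4/7})\le Ce^{-cK^{7/3}}$ for all $n,K\ge1$. All moments of the rescaled end-to-end distance, diameter and radius of gyration converge to those of $\cX$. In particular
\[
\bE_n\big[|w_n|^2\big]=(1+o(1))\,\frac{\EE[\tau^{-16/7}]}{\EE[\tau^{-8/7}]}\,(\mm n)^{8/7}.
\]
\item The variable $\tau$ has a $C^\infty$ density $p$. If $v_n$ has the parity of $n$ and $(\mm n)^{-4/7}v_n\to z\ne0$, then
\[
(\mm n)^{8/7}\,\bP_n(w_n=v_n)\longrightarrow\frac{3\sqrt3}{2}\cdot\frac{7\,|z|^{-7/4}\,p(|z|^{-7/4})}{8\pi\,\EE[\tau^{-8/7}]}.
\]
\end{enumerate}
\end{atheo}

Our results concern the point $\beta=\log 2$ itself. We do not prove that the free energy is singular there, and we do not obtain the crossover exponent $3/7$, which is also predicted in \cite{DS}.

The paper is organized as follows. Section \ref{sec:ext} states Theorem \ref{thm:c}, on the walk with both ends pinned, and Section \ref{sec:sketch} outlines the argument. Section \ref{sec:perc} contains the percolation representation and the basic estimates. Theorems \ref{thm:a}, \ref{thm:c} and \ref{thm:b} are proved in Sections \ref{sec:a}, \ref{sec:c} and \ref{sec:b}.

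\section{Extension to pinned walks}\label{sec:ext}

For a vertex $v\neq0$, let $\mu_v$ be the measure on self-avoiding walks from $0$ to $v$, of any length, given by $\mu_v(w):=2^{1-H(w)}$. For any functional $F$,
\begin{equation}\label{decomp}
2^{-n}Z_n\,\bE_n[F]=\sum_{v\ne0}\mu_v\big(F;\,|w|=n\big).
\end{equation}
For $\delta>0$, let $w^\delta\in\cC$ be the curve $\delta w$, run so that each step takes time $\mm\delta^{7/4}$.

\begin{atheo}\label{thm:c}
\begin{enumerate}[(1)]
\item If $\delta\to0$ and $\delta v\to z\neq0$, the image of $\mu_v$ under $w\mapsto w^\delta$ converges weakly in $\cC$ to the law of $S_z\eta$.
\item The variable $\tau$ has a $C^\infty$ density $p$ and, with $n$ ranging over the integers of the parity of $v$,
\[
\lim_{|v|\to\infty}\ \sup_n\Big|\,|v|^{7/4}\mu_v(|w|=n)-2\mm\,p\big(\mm n|v|^{-7/4}\big)\Big|=0 .
\]
\end{enumerate}
\end{atheo}

This explains the value of $\gamma$. About $n^{8/7}$ vertices contribute to \eqref{decomp}, each with a mass of order $1/n$.

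\section{Sketch of the proof of Theorem \ref{thm:a}}\label{sec:sketch}

The plan is borrowed from \cite{CP}, where it is based on Davis and McDonald \cite{DM}: convergence in distribution and a smoothness estimate give a local limit theorem, and a Riemann sum then changes the conditioning. Here there are no independent increments, and both inputs need new proofs.

\begin{enumerate}[(1)]
\item We realize $\mu_v$ as the path that joins two defects in critical percolation. This is the loop representation with disorder points used by Khristoforov and Smirnov \cite{KS}. It keeps its form when part of the configuration is revealed, which allows us to steer the path with black circuits.

\item We bound the characteristic function of the length at frequency $t$ by $C\exp(-c|v|\,|t|^{4/7})$. As in Dobrushin and Tirozzi \cite{DT}, we condition so as to make independent summands appear. Modifications of bounded size would only smooth the length on the scale $\sqrt n$, whereas it fluctuates on the scale $n$. We therefore resample discs of radius about $|t|^{-4/7}$. Since the four-arm exponent exceeds $1$, the path meets many such discs that can be resampled without changing any outside connection.

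\item We prove Theorem \ref{thm:c}(1). Short arcs of the path are arcs of ordinary exploration paths in small discs. This gives tightness and the parametrization. We then show that these explorations determine the limit, and we send one defect to infinity by a M\"obius map in order to use \cite{Ji}.

\item Fourier inversion gives a local limit theorem for the length, jointly with the path stopped near its endpoint. We sum it over the endpoint and remove the stopping.
\end{enumerate}

\section{A percolation representation}\label{sec:perc}

The letters $c,C$ denote positive constants that may change from line to line. A \emph{path} is a self-avoiding lattice path. We write $B(x,r)$ for the closed disc and $A(x;r,R):=B(x,R)\setminus B(x,r)$. A path \emph{crosses} this annulus if it has a vertex in $B(x,r)$ and a vertex outside $B(x,R)$.

\subsection{Known results}\label{sec:known}

Let $\sigma$ colour the hexagons black or white, independently and with probability $1/2$. Let $\partial\sigma$ be the set of edges that separate different colours. We use the following facts.

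\begin{enumerate}[(P1)]
\item (Russo--Seymour--Welsh; see \cite{We}.) For $r\ge10$, the annulus $A(x;r,2r)$ contains a black circuit of hexagons around $x$ with probability at least $c$. Hence, for $1\le r<R$, a chain of white hexagons traverses $A(x;r,R)$ with probability at most $C(r/R)^c$.

\item (\cite[Theorem 1.3]{DGLZ}.) A given edge lies on a path of $\partial\sigma$ that reaches distance $R$ from it with probability at most $CR^{-1/4}$.

\item (The four-arm exponent is $5/4$ \cite{SW}.) For $\alpha\in(0,1)$ and $s\ge s_0(\alpha)$, the set $\partial\sigma$ contains four edge-disjoint paths crossing $A(x;\alpha s,s)$ with probability at most $C\alpha^{9/8}$.

\item (\cite[Theorem 1.4]{HLS}, with the normalization given by \cite[Theorem 1.3]{DGLZ}.) Let $D$ be a disc and $x,y$ distinct points of $\partial D$. Approximate $D$ by a simply connected union $D_\delta$ of hexagons of $\delta\HH$. Recolour the hexagons around $D_\delta$, in black along the counterclockwise arc from $x$ to $y$ and in white along the other arc. The \emph{exploration} $\psi_\delta^{D,x,y}$ is the resulting interface from $x$ to $y$. There is a constant $\mm$ such that, if each step takes time $\mm\delta^{7/4}$, every exploration converges in law in $\cC$ to a naturally parametrized chordal $\SLE_6$.

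\item A \emph{quad} is a topological rectangle. For a quad $Q$ in the interior of $D$, let $\chi_\delta(Q)$ be the pair of indicators of a black and of a white crossing of $Q$. Countably many explorations of $D$ and variables $\chi_\delta(Q)$ converge jointly in law. With curves taken modulo parametrization, the limit law is conformally invariant (\cite{CN6}, \cite[Section 2.3]{GPS}). In the limit, the explorations are measurable functions of the variables $\chi(Q)$ \cite[Theorem 6.10]{HS}. For any line $L$, the quads in $D\setminus L$ generate the same $\sigma$-field, up to null sets, as all the quads in $D$ \cite[Theorem 1.19]{SS}.

\item (\cite[Theorem 2]{Ji}.) Start a path at the midpoint of an edge at the origin. At each step choose uniformly among the continuations that can be prolonged into an infinite path. After rescaling, this path converges in law to whole-plane $\SLE_6$ from $0$ to $\infty$, modulo parametrization and for the spherical metric. Almost surely the limit curve does not return to $0$, misses any given point, and visits a new point in every time interval (see \cite{La}).
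\end{enumerate}

\subsection{Two defects}

Fix a vertex $v\ne0$ and call $0$ and $v$ the \emph{sources}. Let $\ell$ be a finite set of edges whose vertices of odd degree are the sources, and set
\[
\xi:=\ell\sd\partial\sigma .
\]
A finite set of edges with all degrees even is the boundary of a finite set of hexagons, and reversing the colours of these hexagons preserves the law of $\sigma$. So the law $\PP_v$ of $\xi$ is invariant under symmetric difference with any such set, and it does not depend on $\ell$. In a disc that contains no source, $\xi$ is distributed as $\partial\sigma$, because $\ell$ can be chosen to avoid the disc. The restrictions of $\xi$ to sets at mutual distance more than $4$ are independent.

In $\xi$ the sources have degree $1$ or $3$, and the other vertices have degree $0$ or $2$. The component of $0$ is finite, since it cannot cross a black circuit around $\ell$. By parity it contains $v$. For an edge $e$ at the origin, $\xi$ contains at most one path from $0$ to $v$ that starts with $e$. Let $\cA^e$ be the event that there is one, and call it $\omega^e$.

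For a set of edges $K$, let $\sigma^K$ be obtained from $\sigma$ by making black all the hexagons that border $K$. The bounds of (P1) remain true for $\sigma^K$.

\begin{lemma}\label{lem:rep}
For every bounded $F$,
\begin{equation}\label{rep}
\mu_v(F)=\sum_e\EE_v\big[F(\omega^e);\,\cA^e\big].
\end{equation}
Moreover, let $K$ be a connected set of edges.
\begin{enumerate}[(i)]
\item If $K$ is finite then, given $\xi\cap K=\ell\cap K$, the set $\xi$ is distributed as $\ell\sd\partial\sigma^K$.
\item If $K^c$ is finite then, given $\xi\cap K$, the set $\xi\setminus K$ is uniform among the subsets of $K^c$ that give every degree its correct parity. If $\lambda$ is one of these subsets, $\xi\setminus K$ is distributed as $\lambda\sd\partial\sigma^K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two adjacent edges border a common hexagon. Hence $\partial\sigma$ avoids a connected set $K$ if and only if all the hexagons bordering $K$ have the same colour, which we may take to be black. This proves (i). With $\ell=K=w$ it also gives $\PP_v(w\subset\xi)=2^{1-H(w)}$, which is \eqref{rep}. The uniformity in (ii) follows from the invariance of $\PP_v$. Finally, each subset of $K^c$ with even degrees is the boundary of exactly one colouring that is black along $K$.
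\end{proof}

\subsection{Useful bounds}

For a source $y$ and $1\le r<R\le|v|/2$, let $\cT(y;r,R)$ be the event that $\xi$ contains a path from $y$ to the outside of $B(y,R)$ and a second path, edge-disjoint from the first, that crosses $A(y;r,R)$.

\begin{lemma}\label{lem:single}
We have $\PP_v(\cT(y;r,R))\le C(r/R)^c$.
\end{lemma}

\begin{proof}
Let $w$ be a path from $y$ stopped at its first vertex outside $B(y,R)$. For a given first edge the events $\{w\subset\xi\}$ are disjoint. Condition on one of them and apply Lemma \ref{lem:rep}(i), with $K=w$ and with $\ell$ equal to $w$ followed by a path outside $B(y,R)$. A second crossing then lies in $\partial\sigma^K$, so that a white chain runs along it. We conclude by (P1).
\end{proof}

\begin{lemma}\label{lem:chord}
Let $D'\subset D\subset D''$ be discs, each in the interior of the next, let $M$ be dense in $\partial D$, and let $\eps>0$. There is a finite set $M_\eps\subset M$ such that, for small $\delta$, the following holds with probability at least $1-\eps$. If a path of $\delta\,\partial\sigma$ has both ends outside $D''$, then each of its subpaths contained in $D'$ is, up to reversal, a subpath of $\psi_\delta^{D,x,y}$ for some $x,y\in M_\eps$.
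\end{lemma}

\begin{proof}
Prolong the subpath in both directions as long as the two hexagons bordering the current edge lie in $D_\delta$. We obtain a chord whose ends $q_1,q_2$ are vertices of hexagons around $D_\delta$. Let $2d$ be the smaller of the distances from $\partial D$ to $D'$ and to $\partial D''$. If $|q_1-q_2|\le b$, the annulus $A(q_1;b,d)$ is crossed four times: twice by the chord, and once by each remaining part of the path. Cover $\partial D$ by $O(1/b)$ discs of radius $b$. By (P3), for small $\delta$, this happens for some chord with probability $O(b^{1/8})$. Fix $b$ so that this is less than $\eps$.

Let $M_\eps$ be $b/10$-dense in $\partial D$. If $|q_1-q_2|>b$, we can choose $x,y\in M_\eps$ so that one end of the chord is on the black arc and the other is on the white arc. The black side of the chord is then connected to the black arc, and its white side to the white arc. So the chord cannot lie on a closed interface, and it belongs to the exploration.
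\end{proof}

\begin{lemma}\label{lem:slow}
For every $\eps>0$ there is $a>0$ such that, for all $s\ge1$ and $x\in\C$, the probability that a path of $\partial\sigma$ with fewer than $as^{7/4}$ steps crosses $A(x;s,2s)$ is at most $\eps$.
\end{lemma}

\begin{proof}
By translation we may assume $|x|\le2$. By decreasing $a$ we may assume that $s$ is large. Rescale by $\delta=1/s$, and choose finitely many points $y$ that are $1/30$-dense on the circle $|y|=3/2$. Consider a crossing that runs from one side of the annulus to the other. It has a subpath of diameter at least $1/20$ in one of the discs $B(y,1/10)$, and its ends are outside $B(y,2/5)$. Apply Lemma \ref{lem:chord} with $D=B(y,1/5)$. With probability at least $1-\eps/2$, all such subpaths belong to a fixed finite family of explorations. By (P4) this family is tight in $\cC$. Hence, for some $a>0$ and with probability at least $1-\eps/2$, none of its members moves by $1/20$ in time less than $\mm a$.
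\end{proof}

The next lemma is a standard Peierls argument.

\begin{lemma}\label{lem:peierls}
There are $\eps_0,c,C>0$ with the following property. Let $s\ge10$ and $\rho\ge Cs$, and suppose that $A:=A(y;\rho/2,\rho)$ contains no source. For $u\in s\Z^2$, let $E_u$ be an event that depends only on the edges in $B(u,10s)$ and satisfies $\PP(\partial\sigma\in E_u)\ge1-\eps_0$. Then, with $\PP_v$-probability at least $1-Ce^{-c\rho/s}$, every path crossing $A$ meets $B(u,s)$ for at least $c\rho/s$ points $u$, at mutual distance at least $30s$, such that $B(u,15s)\subset A$ and $\xi\in E_u$.
\end{lemma}

\begin{proof}
Tile the plane by squares of side $s$ centred on $s\Z^2$. Between the radii $0.6\rho$ and $0.9\rho$, a crossing meets a chain of $m=\lfloor\rho/(10s)\rfloor$ distinct squares, each touching the next. There are at most $Cm^28^m$ such chains. In each chain fix $k=\lceil m/61^2\rceil$ centres at mutual distance at least $30s$. The corresponding events are independent under $\PP_v$, and each has probability at least $1-\eps_0$. At least half of them fail with probability at most $2^k\eps_0^{k/2}$. A union bound concludes if $\eps_0$ is small.
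\end{proof}

\begin{corollary}\label{cor:fast}
If $A(y;\rho/2,\rho)$ contains no source, the probability that it is crossed by a path of $\xi$ with at most $n$ steps is at most $C\exp\big(-c(\rho\,n^{-4/7})^{7/3}\big)$.
\end{corollary}

\begin{proof}
We may assume $n\ge\rho/2$. Take $a$ from Lemma \ref{lem:slow} with $\eps=\eps_0$, and let $E_u$ be the event that every crossing of $A(u;s,2s)$ has at least $as^{7/4}$ steps. On the event of Lemma \ref{lem:peierls}, every crossing of the large annulus has at least $ca\rho s^{3/4}$ steps. This exceeds $n$ if $s=C'(n/\rho)^{4/3}$ with $C'$ large. Then $s\ge10$ and $\rho/s=(\rho\,n^{-4/7})^{7/3}/C'$. If $\rho<Cs$ the bound is trivial.
\end{proof}

\section{Proof of Theorem \ref{thm:a}}\label{sec:a}

We use Theorem \ref{thm:c}(1), whose proof in Section \ref{sec:conv} does not depend on the present section. The other input is the following smoothness estimate.

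\begin{proposition}\label{pro:smooth}
Let $y$ be a source, $0<\rho\le|v|/2$, and $e$ an edge at the origin. Let $Y$ be a complex random variable that depends only on the edges of $\xi$ not contained in $B(y,\rho)$. Then, for $|t|\le\pi/2$ and $n\ge1$,
\begin{align}
\big|\EE_v\big[Ye^{it|\omega^e|};\,\cA^e\big]\big|&\le C\,\|Y\|_2\,\exp\big(-c\rho|t|^{4/7}\big),\label{cf}\\
\big|\EE_v\big[Y;\,\cA^e,\,|\omega^e|=n\big]\big|&\le C\,\|Y\|_2\,\rho^{-7/4}.\label{atom}
\end{align}
\end{proposition}

For $\eps\in(0,1/4)$ and a walk $w$ from $0$ to $v$, let $w^{\delta,\eps}$ be $w^\delta$ stopped at the first vertex of $w$ in $B(v,\eps|v|)$. Let $\eta^\eps$ be $\eta$ stopped when it hits $B(1,\eps)$. This hitting time is monotone in $\eps$, so it is almost surely continuous at $\eps$ for all $\eps$ outside a countable set. We only use such values of $\eps$.

\begin{proposition}\label{pro:llt}
Given $\eta^\eps$, the variable $\tau$ almost surely has a continuous density $p^\eps$. Let $\delta=(\mm n)^{-4/7}$, let $v$ have the parity of $n$, and suppose that $\delta v\to z\ne0$ as $n\to\infty$. Then, for $F$ bounded and continuous on $\cC$,
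\[
n\,\mu_v\big(F(w^{\delta,\eps});\,|w|=n\big)\longrightarrow 2\,\EE\big[F(S_z\eta^\eps)\,|z|^{-7/4}\,p^\eps(|z|^{-7/4})\big].
\]
\end{proposition}

\subsection{Proof of Proposition \ref{pro:smooth}}

\subsubsection{Resampling one disc}
Let $r<s$ and suppose that $B(x,2s)$ contains no source. Call an edge \emph{inner} if it is contained in $B(x,s)$. From each edge of $\xi$ with exactly one endpoint in $B(x,s)$, follow $\xi$ into the disc until it leaves the disc or reaches a vertex of $B(x,r)$. These paths are the \emph{strands} of $x$. This is the inward exploration of an annulus used in \cite{GPS}. Let $\cG_x$ be generated by the strands and by the states of the edges that are not inner.

By parity, an even number of strands reach $B(x,r)$. We say that $x$ is \emph{simple} if exactly two do, and we call their endpoints $q_1,q_2$ the \emph{tips}. The remaining inner edges of $\xi$ then consist of loops and of a path from $q_1$ to $q_2$. We call this path the \emph{link} of $x$, and denote its length by $X_x$. When $x$ is simple, any path of $\xi$ with both ends outside $B(x,s)$ that meets $B(x,r)$ contains the link.

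Let $K$ consist of the strands and of all the edges that are not inner. This set is connected, and the event that the strands take given values is determined by $\xi\cap K$. So Lemma \ref{lem:rep}(ii) applies:
\begin{equation}\label{resample}
\text{given }\cG_x,\qquad \xi\setminus K\ \text{ is distributed as }\ \lambda\sd\partial\sigma^K,
\end{equation}
for any path $\lambda$ that joins the tips inside $B(x,r)$. In particular
\[
\varphi_x(t):=\EE\big[e^{itX_x}\,\big|\,\cG_x\big]
\]
depends only on the strands. All of this applies equally to $\partial\sigma$ in place of $\xi$.

\begin{lemma}\label{lem:long}
For all $b,N>0$ there are $q>0$ and $r_0$ such that, if $r\ge r_0$, $x$ is simple and $|q_1-q_2|\ge br$, then $\PP(X_x\ge Nr^{7/4}\mid\cG_x)\ge q$.
\end{lemma}

\begin{proof}
Let $\theta$ be small compared with $b$, and put $h=\theta r$. We join the tips by a winding curve. From each tip, go radially to the circle of radius $r/2$ around $x$. Then move the two ends apart along this circle until they are opposite. Join them by a square wave whose parallel segments have length $r/4$, are spaced by $30h$, and fill a square of side $r/4$ centred at $x$.

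This curve has length at most $Cr/\theta$. On the parallel segments, away from their ends, choose $m\ge c\theta^{-2}$ points $y_i$ at mutual distance at least $30h$. Every connection between the tips within the $3h$-neighbourhood of the curve meets all the discs $B(y_i,5h)$. Here $c$ and $C$ are absolute constants. Let $\lambda$ be a path in $B(x,r)$ that joins the tips and follows the curve at bounded distance, and use \eqref{resample}.

Place points $z_j$ along the curve with spacing $h/2$. Let $G$ be the event that $\sigma^K$ has a black circuit in each annulus $A(z_j;h,2h)$. By (P1) and the Harris inequality, $\PP(G)\ge e^{-C_1m}$ for large $r$, with $C_1$ absolute. On $G$, draw the circuits through the centres of their hexagons, and let $V$ be the union of their open interiors. Then $\lambda\subset V$. The link can meet $\partial V$ only on an edge between two black hexagons. Such an edge of the link belongs to $\lambda$, hence lies in $V$. So the link stays in $V$, and it crosses all the annuli $A(y_i;5h,10h)$.

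Applying \eqref{resample} with another $\lambda$, which avoids $B(x,r/2)$, shows that the configuration in this disc is distributed as $\partial\sigma$ given $\cG_x$. Fix an absolute $\eps$ such that $2\sqrt\eps\le\frac12e^{-C_1}$, and take $a$ from Lemma \ref{lem:slow}. By independence, the probability that at least half of the $m$ annuli have a crossing with fewer than $a(5h)^{7/4}$ steps is at most $2^m\eps^{m/2}\le\frac12e^{-C_1m}$. Thus, with conditional probability at least $\frac12e^{-C_1m}$,
\[
X_x\ge\tfrac m2\,a\,(5h)^{7/4}\ge c\,\theta^{-1/4}r^{7/4}.
\]
It remains to choose $\theta$ so small that $c\,\theta^{-1/4}\ge N$.
\end{proof}

\subsubsection{Finding discs to resample}

\begin{lemma}\label{lem:good}
There are $\alpha\in(0,1/10)$ and $c_*,C>0$, and for each $t\in(0,\pi/2]$ a scale $s\in[10,Ct^{-4/7}]$, with the following property. Put $r=\alpha s$, and call $x\in\frac r4\Z^2$ \emph{good} if it is simple and $|\varphi_x(t)|\le1-c_*$. For every $u$, with probability at least $1-\eps_0$, every path of $\partial\sigma$ crossing $A(u;s,4s)$ meets $B(x,r)$ for some good $x\in B(u,5s)$.
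\end{lemma}

\begin{proof}
We choose constants $\alpha$, $b$ and $N$ in this order, and take $s\ge s_0$ with $s_0$ large in terms of them. There are at most $C\alpha^{-2}$ grid points in $B(u,5s)$.

\emph{Choice of $\alpha$.} A crossing meets $B(x,r/2)$ for at least $1/\alpha$ of these points. It lies on a loop of diameter at least $3s$, which must leave $B(x,s)$. So for each such $x$, either $A(x;r,s)$ has four edge-disjoint crossings, or $x$ is simple and its link meets $B(x,r/2)$. By (P3), the expected number of grid points with four crossings is at most $C\alpha^{-7/8}$. For small $\alpha$, their number is less than $1/\alpha$ with probability at least $1-\eps_0/3$.

\emph{Choice of $b$.} If $x$ is simple and $|q_1-q_2|<br$, use \eqref{resample} with $\lambda\subset B(q_1,2br)$. The link can reach $B(x,r/2)$ only if a white chain of $\sigma^K$ traverses $A(q_1;3br,r/3)$. This has conditional probability at most $Cb^c$. For small $b$, it happens at no grid point with probability at least $1-\eps_0/3$.

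\emph{Choice of $N$.} Each edge of a link lies on a loop of diameter at least $0.9s$. By (P2), $\EE[X_x;\,x\text{ simple}]\le Cs^{7/4}$. For large $N$, with probability at least $1-\eps_0/3$, all simple grid points satisfy $\EE[X_x\mid\cG_x]\le Ns^{7/4}$.

Therefore, with probability at least $1-\eps_0$, every crossing meets $B(x,r)$ for a simple $x$ with
\[
|q_1-q_2|\ge br\qquad\text{and}\qquad\EE[X_x\mid\cG_x]\le Ns^{7/4}.
\]
We show that such a point is good if $s$ is well chosen. Let $X,X'$ be independent, with the law of $X_x$ given $\cG_x$. Then
\begin{equation}\label{cos}
1-|\varphi_x(t)|^2=\EE\big[1-\cos t(X'-X)\big].
\end{equation}
By Markov's inequality $\PP(X\le2Ns^{7/4})\ge\frac12$. By Lemma \ref{lem:long}, $\PP(X'\ge3Ns^{7/4})\ge q$ for a constant $q>0$. With $N':=2N/q$ we also have $\PP(X'>N's^{7/4})\le q/2$. Hence $X'-X\in[Ns^{7/4},N's^{7/4}]$ with probability at least $q/4$. If $t\le t_0:=1/(N's_0^{7/4})$, define $s$ by $tN's^{7/4}=1$. Then \eqref{cos} is at least $\frac q4(1-\cos(N/N'))$.

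If $t_0<t\le\pi/2$, take $s=s_0$. The tips can be joined inside $B(x,r)$ by two paths that differ only at one hexagon near $x$, one using two of its sides and the other the remaining four. By \eqref{resample}, each of them is the link with probability at least $2^{-Cs_0^2}$. So \eqref{cos} is at least $2^{-2Cs_0^2}(1-\cos2t_0)$.
\end{proof}

\subsubsection{Conclusion}
By conjugation we may assume $t>0$. Take $s$ and $r$ from Lemma \ref{lem:good}. If $\rho<Cs$ then \eqref{cf} is trivial, so we assume that Lemma \ref{lem:peierls} applies to $A:=A(y;\rho/2,\rho)$.

Consider the points $x\in\frac r4\Z^2$ with $B(x,2s)\subset A$. Mark each of them with probability $1/2$, independently of each other and of $\xi$. Let $\Lambda$ be the set of marked points that have no other marked point within distance $3s$. Each point belongs to $\Lambda$ with probability at least $c$, and these events are independent for points more than $6s$ apart.

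Let $\cG$ be generated by $\Lambda$, by the strands of the points of $\Lambda$, and by the states of all the edges other than the inner edges of simple points of $\Lambda$. The variable $Y$ is $\cG$-measurable. A link always joins its two tips, so $\cA^e$ is $\cG$-measurable too, and on this event
\[
|\omega^e|=T+\sum_{x\in J}X_x ,
\]
where $T$ and the set $J$ of simple points of $\Lambda$ whose link is used by $\omega^e$ are $\cG$-measurable. The discs $B(x,s)$, $x\in\Lambda$, are disjoint. By Lemma \ref{lem:rep}(ii), the $X_x$ are therefore independent given $\cG$, with characteristic functions $\varphi_x$. If $W$ is the number of good points in $J$, the Cauchy--Schwarz inequality gives
\[
\big|\EE_v\big[Ye^{it|\omega^e|};\,\cA^e\big]\big|\le\|Y\|_2\ \EE_v\big[(1-c_*)^{2W};\,\cA^e\big]^{1/2}.
\]
The path $\omega^e$ crosses $A$. Apply Lemma \ref{lem:peierls} to the events of Lemma \ref{lem:good}. Outside an event of probability $Ce^{-c\rho/s}$, this path meets $B(x,r)$ for at least $c\rho/s$ good points $x$, at mutual distance at least $20s$ and with $B(x,2s)\subset A$. Given $\xi$, they belong to $\Lambda$ independently, each with probability at least $c$. Hence the last expectation is at most $Ce^{-c\rho/s}$. Since $s\le Ct^{-4/7}$, this proves \eqref{cf}.

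The lattice is bipartite, so \eqref{atom} is trivial unless $v$ has the parity of $n$. In that case $|\omega^e|-n$ is even, and
\begin{equation}\label{inv}
\mathbf 1_{\{|\omega^e|=n\}}=\frac1\pi\int_{-\pi/2}^{\pi/2}e^{it(|\omega^e|-n)}\,dt .
\end{equation}
Integrating \eqref{cf} gives \eqref{atom}.\qed

\subsection{Proof of Proposition \ref{pro:llt}}

Each step of $w^\delta$ takes time $1/n$. Put
\[
\Phi_n(u):=\mu_v\big(F(w^{\delta,\eps})\,e^{iu|w|/n}\big),\qquad \Phi(u):=\EE\big[F(S_z\eta^\eps)\,e^{iu|z|^{7/4}\tau}\big].
\]
By Theorem \ref{thm:c}(1) and the choice of $\eps$, $\Phi_n(u)\to\Phi(u)$ for every $u$.

Follow $\xi$ from the edge $e$ until its first vertex in $B(v,\eps|v|)$, and let $Y$ be the value of $F$ on the rescaled path. Set $Y=0$ if $e\notin\xi$ or if the path returns to $0$ first. This variable does not depend on the edges contained in $B(v,\eps|v|)$. By \eqref{rep} and \eqref{cf},
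\begin{equation}\label{domcf}
|\Phi_n(u)|\le C\,\|F\|_\infty\exp\big(-c\,\eps\,|\delta v|\,|u|^{4/7}\big),\qquad|u|\le n\pi/2 .
\end{equation}
Let $n\to\infty$ with $z=1$, and take the supremum over continuous complex $F$ with $|F|\le1$. We get
\[
\EE\big|\EE[e^{iu\tau}\mid\eta^\eps]\big|\le C\exp\big(-c\,\eps|u|^{4/7}\big).
\]
So the conditional characteristic function of $\tau$ is almost surely integrable, and its inverse Fourier transform is a continuous density $p^\eps$. Finally, by \eqref{inv}, \eqref{domcf} and dominated convergence,
\[
n\,\mu_v\big(F(w^{\delta,\eps});\,|w|=n\big)=\frac1\pi\int_{-n\pi/2}^{n\pi/2}e^{-iu}\Phi_n(u)\,du\longrightarrow\frac1\pi\int_\R e^{-iu}\Phi(u)\,du .
\]
By Fubini's theorem, this is the limit in the statement.\qed

\subsection{Summing over the endpoint. End of the proof of Theorem \ref{thm:a}}

\begin{lemma}\label{lem:dom}
For $v\ne0$, $n\ge1$ and $R\ge|v|$,
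\[
\mu_v\big(|w|=n,\ \max_i|w_i|\ge R\big)\le C\,|v|^{-7/4}\exp\big(-c(Rn^{-4/7})^{7/3}\big).
\]
\end{lemma}

\begin{proof}
Let $\rho=0.9|v|$ if $|v|\ge R/3$, and $\rho=0.9R$ otherwise. Then $\rho\ge0.3R$, and the annulus $A(0;\rho/2,\rho)$ contains no source and is disjoint from $B(0,|v|/4)$. The walk crosses it in at most $n$ steps. Let $Y$ be the indicator that $\xi$ contains such a crossing. Apply \eqref{atom} in the disc $B(0,|v|/4)$, and then Corollary \ref{cor:fast}.
\end{proof}

Let $\delta=(\mm n)^{-4/7}$. With $R=|v|$ the lemma gives
\begin{equation}\label{dom}
n\,\mu_v(|w|=n)\le C\,|\delta v|^{-7/4}\exp\big(-c|\delta v|^{7/3}\big),
\end{equation}
which is an integrable function of $\delta v\in\C$. The vertices of a given parity form a lattice with $2/(3\sqrt3)$ points per unit area. By \eqref{decomp}, Proposition \ref{pro:llt} and dominated convergence,
\[
n\delta^2\,2^{-n}Z_n\,\bE_n\big[F(w^{\delta,\eps})\big]\longrightarrow\frac4{3\sqrt3}\int_\C\EE\big[F(S_z\eta^\eps)\,|z|^{-7/4}p^\eps(|z|^{-7/4})\big]\,d^2z ,
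\]
and the integral converges. Write $z=t^{-4/7}e^{i\theta}$, so that $|z|^{-7/4}d^2z=\frac47t^{-8/7}dt\,d\theta$. Since $p^\eps$ is the density of $\tau$ given $\eta^\eps$, the limit equals
\begin{equation}\label{limit}
\frac{32\pi}{21\sqrt3}\ \EE\big[\tau^{-8/7}F(S_{U\tau^{-4/7}}\,\eta^\eps)\big].
\end{equation}
Take $F=1$ and note that $n\delta^2=\mm^{-8/7}n^{-1/7}$. This shows that $\EE[\tau^{-8/7}]<\infty$ and gives the asymptotics of $Z_n$. The expectation is positive because $\tau<\infty$.

Dividing by the case $F=1$, we see that under $\bP_n$ the curve $w^{\delta,\eps}$ converges in law to $\cX$ stopped when it comes within distance $\eps|\cX(1)|$ of its endpoint. As $\eps\to0$, this stopped curve converges uniformly to $\cX$. It remains to show that, for every $b>0$,
\begin{equation}\label{unstop}
\lim_{\eps\to0}\ \limsup_{n\to\infty}\ \bP_n\Big(\sup_t|w^\delta(t)-w^{\delta,\eps}(t)|>b\Big)=0 .
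\end{equation}
By \eqref{dom} we may restrict to endpoints with $1/N\le|\delta v|\le N$, for a fixed $N$. Take $\eps$ with $2N\sqrt\eps<b$. On the event in \eqref{unstop}, the walk leaves $B(v,\sqrt\eps|v|)$ after entering $B(v,\eps|v|)$. In the representation \eqref{rep} this implies $\cT(v;\eps|v|,\sqrt\eps|v|)$. That event does not depend on the edges in $B(0,|v|/4)$, and its probability is at most $C\eps^c$ by Lemma \ref{lem:single}. By \eqref{atom}, each endpoint contributes at most $C\eps^c|v|^{-7/4}$ to \eqref{decomp}. The total is at most $C\eps^cN^{1/4}n^{1/7}$, and \eqref{unstop} follows.\qed

\section{Proof of Theorem \ref{thm:c}}\label{sec:c}

\subsection{Convergence in distribution}\label{sec:conv}

If $\xi$ contains two paths from $0$ to $v$, then $\cT(0;1,|v|/2)$ occurs, and this has vanishing probability. Let $\omega$ be one of the paths, chosen by a fixed rule. By \eqref{rep} it suffices to prove that $\omega^\delta$ converges in law to $S_z\eta$. We work along a sequence $\delta\to0$ and pass to subsequences freely. From now on, discs and annuli refer to the lattice $\delta\HH$.

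\subsubsection{Sending a source to infinity}
Let $L:=z\R$ and $\phi(\zeta):=z\zeta/(z-\zeta)$. This M\"obius map preserves both half-planes bounded by $L$, and it sends the segment $(0,z)$ onto the ray $z(0,\infty)$.

Choose a bi-infinite path $\bar\ell$ through $0$ and $v$ that follows the line $v\R$ at bounded lattice distance. Let $\ell$ be its part between $0$ and $v$. Let $\ell_\infty$ be its part that starts at the midpoint of the first edge of $\ell$ and runs through $v$ to infinity. Put $\xi=\ell\sd\partial\sigma$ and $\xi_\infty=\ell_\infty\sd\partial\sigma$, the latter being a set of half-edges. Let $\sigma'$ be $\sigma$ with the colours reversed on one side of $\bar\ell$. It is again a critical percolation, and $\partial\sigma'=\bar\ell\sd\partial\sigma$.

The initial midpoint is the only point of odd degree in $\xi_\infty$, so an infinite path $\omega_\infty$ starts there. This path has the law described in (P6). Indeed, suppose that after some steps both continuations can be prolonged to infinity. Then they lie on a cycle that uses no edge of the past. Symmetric difference with this cycle preserves the law of $\xi_\infty$ and the past, and it exchanges the two continuations.

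Let $\cD$ be the family of discs $D=B(y,a)$, with rational centre and radius, such that $D'':=B(y,2a)$ contains neither $0$ nor $z$. Put $D':=B(y,a/2)$, and fix a countable dense set $M_D\subset\partial D$. Let $\sigma_D=\sigma'$ if $D''$ meets the segment $(0,z)$, and $\sigma_D=\sigma$ otherwise. For small $\delta$, the set $\partial\sigma_D$ coincides with $\xi$ in $D''$ and with $\xi_\infty$ in the disc $\phi(D'')$. Using the colouring $\sigma_D$ in both $D$ and $\phi(D)$, define two families of explorations, indexed by $D\in\cD$ and by distinct $x,y\in M_D$:
\[
\cE_\delta:=\big(\psi_\delta^{D,x,y}\big),\qquad\cE^\infty_\delta:=\big(\psi_\delta^{\phi(D),\phi(x),\phi(y)}\big).
\]
Both are tight by (P4). Let $\cE$ and $\cE^\infty$ be subsequential limits.

\begin{lemma}\label{lem:mobius}
Modulo parametrization, $\cE$ and $\phi^{-1}(\cE^\infty)$ have the same law.
\end{lemma}

\begin{proof}
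By (P5), the limiting explorations of $D$ are a measurable function of the crossing indicators, for $\sigma_D$, of countably many quads $Q\subset D\setminus L$. By conformal invariance, the preimages under $\phi$ of the limiting explorations of $\phi(D)$ are the same function of the indicators of the quads $\phi(Q)$. Passing from $\sigma$ to $\sigma'$ exchanges the black and white indicators in one half-plane and keeps them in the other. Hence $\cE=\Psi\big((\chi(Q))_Q\big)$ and $\phi^{-1}(\cE^\infty)=\Psi\big((\chi(\phi(Q)))_Q\big)$ for a single map $\Psi$. Here $\chi$ refers to $\sigma$, and $Q$ runs over countably many quads that avoid $L$.

The two arguments of $\Psi$ have the same law. Indeed, the two half-planes are independent, and finitely many quads of a half-plane lie in a disc of that half-plane, to which (P5) applies.
\end{proof}

\subsubsection{Tightness and local description of the limits}
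The curves $\omega^\delta$ are tight in $\cC$, for the following three reasons. Their diameters are tight, because a black circuit around $\ell$ confines them. By (P2), an edge at lattice distance $d\ge1$ from the sources belongs to $\omega$ with probability at most $Cd^{-1/4}$, so the durations are tight. Finally, within a bounded set, an arc of given diameter crosses one of finitely many small annuli away from the sources, and Lemma \ref{lem:slow} gives equicontinuity. The bound from (P2) also shows that the expected time spent within distance $b$ of a source is at most $Cb^{7/4}$ as $\delta\to0$.

Enumerate $M_D$. Let $k_\delta(D)$ be the least $k\le\infty$ such that the conclusion of Lemma \ref{lem:chord} holds for $\sigma_D$ with the first $k$ points of $M_D$. By Skorokhod's theorem we may assume that the following converge almost surely:
\begin{itemize}
\item $\omega^\delta$, to a curve $\omega^*$, and $\cE_\delta$, to $\cE$;
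\item each $k_\delta(D)$, to a limit that is finite by Lemma \ref{lem:chord};
\item the indicators of the events $\cT$ at the two sources, for rational radii;
\item the indicators that $\xi$ has four edge-disjoint crossings of an annulus with rational centre and radii.
\end{itemize}

Call a curve from $0$ to $z$ \emph{compatible} with $\cE$ if it lies in $\C\setminus\{0,z\}$ at all intermediate times, and if each such time has a neighbourhood on which the curve is an arc of some $\psi^{D,x,y}\in\cE$ contained in $D'$, up to reversal and reparametrization. The following three statements hold almost surely.

\smallskip
(a) For every $d>0$ there is $b>0$ such that, for small $\delta$, the events $\cT$ with radii $b$ and $d$ fail at both sources. This follows from Lemma \ref{lem:single}. Together with the bound on the time spent near the sources, it shows that $\omega^*$ visits $0$ only at its first instant and $z$ only at its last.

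\smallskip
(b) The curve $\omega^*$ is compatible with $\cE$ and naturally parametrized. Indeed, near an intermediate time it stays in the interior of some $D'$. Since $k_\delta(D)$ is eventually constant, the corresponding piece of $\omega^\delta$ is a piece of one of finitely many explorations, run at the same speed. This passes to the limit. In particular, $\omega^*$ is constant on no time interval.

\smallskip
(c) Let $\cP$ be the set of $\zeta\notin\{0,z\}$ for which there is $d>0$ such that, for every $b<d$, the annulus $A(\zeta;b,d)$ has four edge-disjoint crossings in $\xi$ for infinitely many $\delta$. Then $\cP$ contains no non-constant arc. To see this, fix a small rational $d$ and a compact subset of $\C\setminus\{0,z\}$. By (P3), the corresponding part of $\cP$ is covered by discs of radius $b$ whose expected number is $O(b^{-7/8})$. So $\cP$ has zero one-dimensional Hausdorff measure.

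\smallskip
The compatibility argument in (b) applies equally to $\omega_\infty$ and $\cE^\infty$, with the discs $\phi(D')\subset\phi(D)\subset\phi(D'')$. By (P6), the limit of $\omega_\infty$ is a whole-plane $\SLE_6$, which avoids $0$, $\infty$ and $\phi(\infty)$ at intermediate times. By Lemma \ref{lem:mobius} we can therefore enlarge our probability space so that it carries a whole-plane $\SLE_6$ from $0$ to $z$ that is compatible with $\cE$. We call it $\omega'$ and parametrize it by $[0,1]$, so that it is constant on no interval.

\subsubsection{Identification of the limit}
In view of (b), the next lemma completes the proof of Theorem \ref{thm:c}(1).

\begin{lemma}
Almost surely, $\omega^*=\omega'$ modulo parametrization.
\end{lemma}

\begin{proof}
Take $b$ from (a) with $d=|z|/3$. Let $[t_-,t_+]\subset(0,1)$ be any interval such that $|\omega'(t_-)|<b$ and $|\omega'(t_+)|>|z|/2$. We first approximate $\omega'$ on this interval by curves drawn on $\xi$.

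By compatibility, $[t_-,t_+]$ is covered by overlapping intervals $I_1,\dots,I_k$ on each of which $\omega'$ is an arc of a limiting exploration. The corresponding arcs $\pi^j_\delta$ of the discrete explorations are self-avoiding, lie on $\xi$, and converge uniformly to $\omega'$ on $I_j$. By (c), we can choose increasing times $t_j$ in the interior of $I_j\cap I_{j+1}$ with $\omega'(t_j)\notin\cP$.

For every small $\theta>0$, the restrictions of $\pi_\delta^j$ and $\pi_\delta^{j+1}$ to $[t_j-\theta,t_j+\theta]$ intersect when $\delta$ is small. Otherwise they would provide four disjoint crossings of all the annuli around $\omega'(t_j)$ with some fixed outer radius, and this point would be in $\cP$. We switch from $\pi^j_\delta$ to $\pi^{j+1}_\delta$ at such an intersection, and let $\theta\to0$ slowly. This produces continuous curves $\pi_\delta$, drawn on $\xi$, that converge uniformly to $\omega'$ on $[t_-,t_+]$.

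For small $\delta$, the curve $\pi_\delta$ avoids the sources and contains a crossing of $A(0;b,|z|/3)$. By (a), it shares an edge with $\omega$. All degrees are at most $2$ away from the sources, so $\pi_\delta$ lies entirely on $\omega$. Thus $\pi_\delta=\omega^\delta\circ g_\delta$ with $g_\delta$ continuous. The functions $g_\delta$ are equicontinuous, since otherwise $\omega^*$ would be constant on an interval. A subsequential limit $g$ satisfies $\omega'=\omega^*\circ g$ on $[t_-,t_+]$.

If $g$ were not monotone, $\omega'$ would spend a time interval retracing its past, contrary to (P6). So $\omega'|_{[t_-,t_+]}$ is a reparametrized arc of $\omega^*$. Let $t_-\downarrow0$ and $t_+\uparrow1$. By (a), the ends of this arc tend to the initial and final times of $\omega^*$, and the lemma follows.
\end{proof}

\subsection{The local limit theorem}

Take $\delta=1/|v|$ and put $h:=\mm|v|^{-7/4}$. It suffices to argue along sequences for which $\delta v$ converges. By part (1), $\Phi_v(u):=\mu_v(e^{iuh|w|})$ converges to $\EE[e^{iu\tau}]$. By \eqref{rep} and \eqref{cf} with $Y=1$ and $\rho=|v|/2$,
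\[
|\Phi_v(u)|\le C\exp\big(-c|u|^{4/7}\big),\qquad|u|\le\pi/(2h).
\]
The limit satisfies the same bound, so $\tau$ has a $C^\infty$ density $p$. By \eqref{inv}, for $n$ of the parity of $v$,
\[
\big|h^{-1}\mu_v(|w|=n)-2p(hn)\big|\le\frac1\pi\int_\R\Big|\Phi_v(u)\mathbf 1_{\{|u|\le\pi/(2h)\}}-\EE[e^{iu\tau}]\Big|\,du .
\]
The right-hand side does not depend on $n$, and it tends to $0$ by dominated convergence.\qed

\section{Proof of Theorem \ref{thm:b}}\label{sec:b}

Apply Lemma \ref{lem:dom} with $R=\max(|v|,Kn^{4/7})$ and sum over $v$. By \eqref{decomp},
\begin{align*}
2^{-n}Z_n\,\bP_n\big(\max_i|w_i|\ge Kn^{4/7}\big)&\le Ce^{-cK^{7/3}}\sum_{v\ne0}|v|^{-7/4}\exp\big(-c(|v|n^{-4/7})^{7/3}\big)\\
&\le Ce^{-cK^{7/3}}n^{1/7}.
\end{align*}
Theorem \ref{thm:a} gives $2^{-n}Z_n\ge cn^{1/7}$, and the tail bound follows. Every power of $n^{-4/7}\max_i|w_i|$ is thus uniformly integrable, so the convergence in Theorem \ref{thm:a} extends to continuous functionals of polynomial growth. By \eqref{defX}, $\EE[|\cX(1)|^2]=\EE[\tau^{-16/7}]/\EE[\tau^{-8/7}]$. This proves (1).

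For (2), we have $\bP_n(w_n=v_n)=2^nZ_n^{-1}\mu_{v_n}(|w|=n)$. Theorem \ref{thm:c}(2) gives
\[
n\,\mu_{v_n}(|w|=n)\longrightarrow2\,|z|^{-7/4}p(|z|^{-7/4}),
\]
and it remains to insert the asymptotics of $Z_n$.\qed

\end{document}
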